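\documentclass[12pt,leqno]{amsart}
\usepackage{a4wide,amssymb,mathrsfs,stmaryrd,enumerate}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Dir}{Dir}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\bdeta}{\boldsymbol\eta}
\newcommand{\eps}{\varepsilon}
\def\a#1{\llbracket #1\rrbracket}

\begin{document}

\title[Minimizers with analytic interface]{The singular set of Dirichlet energy-minimizers with analytic interface in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

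\begin{abstract}
De Lellis and Zhao proved that a planar multi-valued minimizer of the Dirichlet energy with a real analytic interface has a discrete singular set. We show that in every dimension $m\geq3$ the singular set is countably $(m-2)$-rectifiable. The resulting dimension bound is optimal, and was conjectured by De Lellis, De Philippis, Hirsch and Massaccesi. The main step is a unique continuation theorem at curved analytic interfaces. We also disprove a companion conjecture of the same authors: for $C^\infty$ interfaces even the genuine singularities can have dimension $m-1$.
\end{abstract}

\maketitle

\section{Introduction and main result}

Let $T$ be an $m$-dimensional area minimizing current in $\R^{m+n}$ spanning a smooth submanifold. If $n=1$, then $T$ has no boundary singularities \cite{HS}. If $n\geq2$, the interior singular set has dimension at most $m-2$ \cite{Alm}, but much less is known at the boundary. By \cite{DDHM} the regular points are dense there, yet the singular ones may form a set of the same dimension as the boundary. In suitable smooth metrics a minimizing surface may even have infinite topology \cite{DDH}. These examples are built from functions vanishing to infinite order, and real analytic boundaries are expected to behave better. For $m=2$ this is a conjecture of White \cite{White}. We study the question in all dimensions for the linearized problem, in which the area is replaced by the Dirichlet energy.

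\subsection{Linearized model}
We use the language of \cite{DS} for maps with values in the space $(\mathcal A_Q,\mathcal G)$ of unordered $Q$-tuples $\sum_i\a{P_i}$ of points of $\R^n$. The barycenter is denoted by $\bdeta$. Let $\gamma$ be a hypersurface which separates an open set $\Omega\subset\R^m$ into two parts $\Omega^\pm$, and write $K^\pm=K\cap\Omega^\pm$. The next two definitions come from \cite{DDHM}.

\begin{defn}
A \emph{$(Q-\frac12)$-map with interface $(\gamma,\varphi)$} is a pair $f=(f^+,f^-)$, with $f^+\in W^{1,2}(\Omega^+,\mathcal A_Q)$ and $f^-\in W^{1,2}(\Omega^-,\mathcal A_{Q-1})$, whose traces satisfy $f^+=f^-+\a\varphi$ on $\gamma$. Its energy is $\Dir(f,\Omega)=\int_{\Omega^+}|Df^+|^2+\int_{\Omega^-}|Df^-|^2$. It is \emph{Dir-minimizing} if no compactly supported modification with the same interface has less energy.
\end{defn}

\begin{defn}
A point of $\Omega^\pm$ is \emph{regular} if near it $f^\pm$ consists of harmonic functions whose graphs are pairwise disjoint or equal. A point of $\gamma$ is \emph{regular} if, for some ball $B$ around it, there are harmonic functions $u_1,\dots,u_{Q-1}$ on $B$ and $u_Q$ on $B^+$ such that:
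\begin{enumerate}[(i)]
\item $f^+=\sum_{i\le Q}\a{u_i}$ on $B^+$ and $f^-=\sum_{i<Q}\a{u_i}$ on $B^-$;
\item the graphs of $u_1,\dots,u_{Q-1}$ are pairwise disjoint or equal;
\item over $B^+$, each of them is disjoint from or equal to the graph of $u_Q$.
\end{enumerate}
All other points of $\Omega$ form the \emph{singular set} $\Sigma_f$. A singular point on $\gamma$ is \emph{of crossing type} if (i) and (ii) can be achieved, and \emph{genuine} otherwise.
\end{defn}

We call a set \emph{$k$-rectifiable} if countably many $k$-dimensional $C^1$ submanifolds cover it up to an $\HH^k$-null set. Away from the interface we have the following refinement of Almgren's dimension bound.

\begin{theorem}[\cite{DMSV}, see also \cite{KW}]\label{t:int}
The singular set of a $Q$-valued Dir-minimizer on an open subset of $\R^m$ is $(m-2)$-rectifiable.
\end{theorem}

Two conjectures about the interface are made in \cite[Chapter 2]{DDHM}. The first is that $\Sigma_f\cap\gamma$ has dimension at most $m-2$ when $\gamma$ and $\varphi$ are real analytic. The second is that the genuine singularities obey the same bound as soon as the interface is $C^3$. De Lellis and Zhao \cite{DZ} settled the first for $m=2$, by showing that $\Sigma_f$ is discrete. Later work on the linear problem has treated boundaries of higher multiplicity \cite{DNS,NR,FR}. In particular, Fleschler and Resende \cite{FR} prove in any dimension that the boundary singular set is $(m-3)$-rectifiable when \emph{all} sheets end on the boundary. To our knowledge the conjecture, in which $Q-1$ sheets cross $\gamma$, has remained open for $m\geq3$. Our main theorem proves it in a stronger form.

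\begin{theorem}\label{t:main}
Let $m\geq3$ and let $f$ be a Dir-minimizing $(Q-\frac12)$-map on $\Omega\subset\R^m$ with interface $(\gamma,\varphi)$. If $\gamma$ and $\varphi$ are real analytic, then $\Sigma_f$ is $(m-2)$-rectifiable. In particular its Hausdorff dimension is at most $m-2$.
\end{theorem}

The dimension is optimal, even for $\Sigma_f\cap\gamma$: add $m-2$ dummy variables to the $\frac23$-homogeneous minimizer of \cite[Section 8]{DZ}.

The planar proof straightens $\gamma$ conformally and then uses Schwarz reflection to find the harmonic function which must be subtracted from all the sheets. Neither tool is available at a general analytic hypersurface when $m\geq3$. We construct a harmonic function order by order at each point instead. The difficulty is to show that this process stops, which is essentially the following statement.

\begin{theorem}\label{t:uc}
Let $m,Q\geq2$, let $f$ be Dir-minimizing with real analytic interface $(\gamma,\varphi)$, and let $x\in\gamma$. Suppose that
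\[
\int_{B_r^+(x)}\mathcal G\big(f^+,Q\a{\bdeta\circ f^+}\big)^2=O(r^N)\quad\text{as $r\to0$, for every $N$.}
\]
Then near $x$ we have $f=(Q\a h,(Q-1)\a h)$ for a harmonic function $h$.
\end{theorem}

The large singular sets constructed in \cite{DDHM} for smooth interfaces are of crossing type. Our last result shows that analyticity is needed to control the genuine singularities as well. Hence the second conjecture is false.

\begin{theorem}\label{t:ex}
For $n=2$ and every $m\geq2$ there is a Dir-minimizing $\frac32$-map, with $\gamma$ real analytic and $\varphi\in C^\infty$, whose genuine singularities form a set of Hausdorff dimension $m-1$.
\end{theorem}

\subsection{Plan of the paper}
Section \ref{s:red} reduces Theorem \ref{t:main} to the points of highest multiplicity, and Section \ref{s:freq} records what we need about the frequency function. The two main new tools follow. In Section \ref{s:harm} we bend an odd harmonic polynomial of degree $k$ so that it vanishes on $\gamma$, losing only a bounded factor at scale $1/k$. Because of this, sheets with infinite order of contact are $e^{-c/r}$-close at distance $r$. In Section \ref{s:PL} we show that such closeness forces them to coincide. Section \ref{s:tan} combines these facts to produce nontrivial tangent functions and to prove Theorem \ref{t:uc}. Theorem \ref{t:main} is proved in Section \ref{s:rect} and Theorem \ref{t:ex} in Section \ref{s:ex}.

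\section{Reduction and preliminaries}\label{s:red}

\subsection{Notation and known facts}
Expressions in a multi-valued map $g$ are summed over a measurable selection $g_i$ of its sheets. For example, $|D_Xg-cg|^2=\sum_i|Dg_i\,X-cg_i|^2$, and $A(Dg,Dg)=\sum_{i,a,b}A_{ab}\,\partial_ag_i\cdot\partial_bg_i$ for a matrix $A$. We write $s[g]=\sum_ig_i$. The map $g\ominus h$ is obtained by subtracting the function $h$ from every sheet, and $\mathring u=u\ominus(\bdeta\circ u)$ for a $Q$-valued $u$. We set
\[
\|g\|_{x,r}^2=r^{-m}\int_{B_r(x)}|g|^2,
\]
and omit $x$ when it is clear. We will use the following facts.
\begin{enumerate}[(F1)]
\item If $u$ is a $Q$-valued Dir-minimizer on a connected open set, then $\bdeta\circ u$ is harmonic and $\mathring u$ is Dir-minimizing. If $u=Q\a0$ on a nonempty open subset, then $u\equiv Q\a0$ \cite[Chapter 3]{DS}.
\item Dir-minimizers with $C^1$ interface are locally H\"older continuous up to $\gamma$. If $g$ minimizes in $B_1$ with interface $(\gamma,0)$, and $\gamma$ is a graph through $0$ with $C^1$ norm at most $1$, then $[g]_{C^{0,\beta}(B_{1/4})}\le C\Dir(g,B_1)^{1/2}$. Here $\beta>0$ and $C$ depend only on $m,n,Q$ \cite[Theorem 3.1]{DZ}.
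\item Let $g_k$ be Dir-minimizers in a ball with bounded energies and interfaces $(\gamma_k,0)$, where the $\gamma_k$ are graphs converging smoothly to a hyperplane $\pi$. If $g_k\to g$ in $L^2$, then $g$ is Dir-minimizing in smaller balls with interface $(\pi,0)$ \cite[Chapter 4]{DDHM}. Convergence refers to the $Q$-valued maps obtained by adding a zero sheet on the negative side.
\item A Dir-minimizer with interface $(\gamma,0)$ satisfies
\begin{equation}\label{e:var}
\int\chi|Dg|^2+g\cdot D_{\nabla\chi}g=0,\qquad\int|Dg|^2\dv X-2DX(Dg,Dg)=0
\end{equation}
for all $\chi\in C^1_c$ and all $C^1_c$ vector fields $X$ tangent to $\gamma$. These are the outer and inner variations of \cite[Proposition 3.1]{DS}; both preserve the interface. For ordinary $Q$-valued minimizers $X$ is arbitrary. The first identity gives the Caccioppoli inequality $r\|Dg\|_r\le C\|g\|_{2r}$.
\end{enumerate}

\subsection{Reduction of Theorem \ref{t:main}}
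As in \cite{DZ}, if $f$ minimizes with interface $(\gamma,\varphi)$ and $h$ is harmonic across $\gamma$, then $f\ominus h$ minimizes with interface $(\gamma,\varphi-h)$. Indeed, for a competitor $g$ the function $s[g]-s[f]$ is in $W^{1,2}$ across $\gamma$ and has compact support. Hence
\[
\Dir(g\ominus h)-\Dir(f\ominus h)=\Dir(g)-\Dir(f)-2\int D(s[g]-s[f]):Dh=\Dir(g)-\Dir(f).
\]
An analytic $\varphi$ has local harmonic extensions by the Cauchy--Kovalevskaya theorem. Since Theorems \ref{t:main} and \ref{t:uc} are local, \emph{we assume until the end of Section \ref{s:rect} that $\gamma$ is analytic and $\varphi=0$.} For $Q=1$ there are no singular points, so we also assume $Q\geq2$.

For $x\in\gamma$ let $\mathscr H_x$ be the space of germs at $x$ of $\R^n$-valued harmonic functions vanishing on $\gamma$. Call $x$ \emph{collapsed} if $f\ominus h$ vanishes near $x$ for some $h\in\mathscr H_x$. Collapsed points are regular, and the set
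\[
Z=\{x\in\gamma: f^+(x)=Q\a0\text{ and $x$ is not collapsed}\}
\]
is closed in $\gamma$.

\begin{theorem}\label{t:Z}
If $m\geq3$, then $Z$ is $(m-2)$-rectifiable.
\end{theorem}

Theorem \ref{t:main} follows by induction on $Q$. Suppose $x\in\gamma$ and $f^+(x)\neq Q\a0$, so that $0$ has multiplicity $Q_1\in\{1,\dots,Q-1\}$ in $f^+(x)$. By (F2), near $x$ the map $f$ splits into a $(Q_1-\frac12)$-minimizer and an ordinary $(Q-Q_1)$-valued minimizer, with values in disjoint sets. A point which is regular for both is regular for $f$. By induction and Theorem \ref{t:int}, $\Sigma_f$ is therefore rectifiable near every point of $\Omega\setminus Z$. Countably many such neighborhoods cover $\Omega\setminus Z$.

We will recognize collapsed points with the following lemma.

\begin{lemma}\label{l:collapse}
Let $g$ be Dir-minimizing with interface $(\gamma,0)$ in a ball $B$ centered on $\gamma$. If $\mathring g^+$ vanishes on $B^+$, then $g=(Q\a h,(Q-1)\a h)$, with $h$ harmonic in $B$ and zero on $\gamma$.
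\end{lemma}

\begin{proof}
We have $g^+=Q\a\eta$, and the interface condition gives $\eta=0$ on $\gamma$. Thus the map $u$ equal to $(Q-1)\a\eta$ on $B^+$ and to $g^-$ on $B^-$ is an ordinary $(Q-1)$-valued minimizer. Apply (F1) to $\mathring u$ and take $h=\bdeta\circ u$.
\end{proof}

\section{First variations and the frequency function}\label{s:freq}

The almost monotonicity of the frequency at a curved interface, and the device of an adapted distance, are due to \cite{DDHM}. We repeat the computation because we need the remainder term, and the dependence of the constants on the frequency.

Fix a compact set $\Gamma\subset\gamma$ and let $\mathbf p$ be the nearest point projection onto $\gamma$. For $x\in\Gamma$ set
\[
d(y)^2=|\mathbf p(y)-x|^2+|y-\mathbf p(y)|^2,\qquad X=\frac{d\,\nabla d}{|\nabla d|^2}.
\]
The function $d^2$ is smooth and equals $|y-x|^2+O(|y-x|^3)$. Hence $|\nabla d|=1+O(d)$, $X=y-x+O(d^2)$ and $DX=\mathrm{Id}+O(d)$. Moreover $X$ is tangent to $\gamma$. Define
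\[
D(r)=\int_{\{d<r\}}|Dg|^2,\qquad H(r)=\int_{\{d=r\}}|\nabla d||g|^2,\qquad I_{x,g}(r)=\frac{rD(r)}{H(r)},
\]
\[
W_{x,g}(r)=\frac1{r^m\|g\|_{x,r}^2}\int_{B_{5r}(x)\setminus B_r(x)}|D_{y-x}g-I_{x,g}(r)g|^2\,dy.
\]

\begin{prop}\label{p:freq}
There are $r_0,C>0$, depending only on $\gamma$ and $\Gamma$, with the following property. Let $x\in\Gamma$ and $\rho\le r_0$. Let $g$ be Dir-minimizing in $B_{3\rho}(x)$ with interface $(\gamma,0)$, and not identically zero near $x$. Then $\ord_xg:=\lim_{r\to0}I_{x,g}(r)$ exists and is finite, and
\begin{equation}\label{e:decay}
\|g\|_r\le Ce^{Ck\rho}(r/\rho)^k\|g\|_\rho\qquad\text{for }0\le k\le\ord_xg\text{ and }r\le\rho/2.
\end{equation}
If $I_{x,g}\le\Lambda$ on $(0,2\rho]$, then
\begin{gather}
\|g\|_t\le C_\Lambda(t/r)^\Lambda\|g\|_r\qquad\text{for }r\le t\le\rho,\label{e:doubling}\\
\int_0^{\rho/6}W_{x,g}(r)\frac{dr}r\le C_\Lambda,\qquad\lim_{r\to0}W_{x,g}(r)=0.\label{e:dini}
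\end{gather}
In particular $\ord_xg=\lim_{r\to0}\log\|g\|_r/\log r$.
\end{prop}

\begin{proof}
If $H(r)=0$, minimality forces $g$ to vanish on $\{d<r\}$. Thus $H>0$. Using \eqref{e:var} with cutoffs depending on $d$, we get for a.e.\ $r$
\[
rD=\int_{\{d=r\}}|\nabla d|\,g\cdot D_Xg,\qquad rD'=(m-2+O(r))D+\frac2r\int_{\{d=r\}}|\nabla d||D_Xg|^2.
\]
Differentiating $rH=\int_{\{d<r\}}\dv(|g|^2d\nabla d)$ gives
\begin{equation}\label{e:H}
\frac{H'}H=\frac{m-1+2I}r+O(1).
\end{equation}
The three identities together yield
\begin{equation}\label{e:I}
I'=O(1)I+\frac2{rH}\int_{\{d=r\}}|\nabla d||D_Xg-Ig|^2,
\end{equation}
where the implicit constants do not depend on $g$. So $e^{Cr}I$ is nondecreasing and $I(0^+)$ exists.

If $k\le I(0^+)$, then $I(t)\geq k(1-Ct)$. By \eqref{e:H}, $H(\lambda t)\le e^{C(1+k)t}\lambda^{m-1+2k}H(t)$ for $\lambda\le1$. We integrate in $t$ and use $\{d<t-Ct^2\}\subset B_t(x)\subset\{d<t+Ct^2\}$. This gives \eqref{e:decay}, since the change of radii costs a factor $(1+C\rho)^{m+2k}$. The proof of \eqref{e:doubling} is the same.

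Finally, if $I\le\Lambda$, then $J(r)=I(r)+C\Lambda r$ is bounded, and $J'$ dominates the last term of \eqref{e:I}. For $t\in[r/2,6r]$ we have $tH(t)+t^2D(t)\le C_\Lambda r^m\|g\|_r^2$ and $|I(t)-I(r)|\le J(6r)-J(r/2)+C_\Lambda r$. Integrating \eqref{e:I} over this interval and replacing $X$ by $y-x$, we find
\[
W(r)\le C_\Lambda\big(J(6r)-J(r/2)+r\big).
\]
This implies \eqref{e:dini}.
\end{proof}

\section{Harmonic functions vanishing on the interface}\label{s:harm}

Given a point of $\Gamma$, we use coordinates $y=(y',y_m)$ centered there in which $\gamma=\{y_m=\zeta(y')\}$, with $\zeta=\sum_{|\beta|\geq2}c_\beta y'^\beta$. \emph{Even} and \emph{odd} refer to the variable $y_m$, and $\Delta'$ is the Laplacian in $y'$. We also use the involution $\sigma(y)=2\mathbf p(y)-y$. It fixes $\gamma$, exchanges its two sides, and satisfies $\sigma(y)=(y',-y_m)+O(|y|^2)$.

\begin{prop}\label{p:bend}
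There are $\rho_0,C>0$, depending only on $\zeta$, with the following property. For every odd harmonic polynomial $p$, homogeneous of degree $k\geq1$, there is a harmonic function $P[p]$ on $B_{\rho_0}$ which vanishes on $\gamma$ and satisfies
\[
P[p]=p+O(|y|^{k+1}),\qquad\|P[p]\|_\rho\le e^{Ck\rho}\|p\|_\rho\quad\text{for }\rho\le\rho_0.
\]
\end{prop}

It is essential for us that no power of $k$ appears in front of the exponential.

\begin{lemma}\label{l:reflect}
There are $L\geq12$ and $r_1,C>0$, depending only on $\gamma$ and $\Gamma$, with the following property. If $x\in\Gamma$, $r\le r_1$, and $w$ is harmonic in $B_{Lr}(x)$ and zero on $\gamma$, then
\[
|w+w\circ\sigma|\le Cr\|w\|_{x,Lr}\quad\text{on }B_{6r}(x).
\]
\end{lemma}

In both proofs we may assume $n=1$. The even and odd harmonic functions with Cauchy data $(a,0)$ and $(0,a)$ on $\{y_m=0\}$ are
\[
\cC[a]=\sum_{i\geq0}\frac{(-1)^iy_m^{2i}}{(2i)!}\Delta'^ia,\qquad\cS[a]=\int_0^{y_m}\cC[a].
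\]

\subsection{Bending a polynomial: Proof of Proposition \ref{p:bend}}
\emph{Step 1. Two operator bounds.} Let $\langle q\rangle^2$ be the mean of $q^2$ on the unit sphere. We claim that, for $q$ harmonic and homogeneous of degree $N$, and for $a(y')$ a homogeneous polynomial,
\begin{equation}\label{e:ops}
\langle\partial_mq\rangle\le\sqrt m\,N\langle q\rangle,\qquad\langle\cC[y_ia]\rangle\le2\langle\cC[a]\rangle\quad(i<m).
\end{equation}
We use the Fischer norm $|\sum q_\beta y^\beta|_F^2=\sum\beta!\,q_\beta^2$. For $q$ as above, $|q|_F^2=m(m+2)\cdots(m+2N-2)\langle q\rangle^2$ by \cite[Theorem 5.14]{ABR}. On homogeneous polynomials of degree $N$, the operators $\partial_i$, multiplication by $y_i$, and $y_m\int_0^{y_m}$ have Fischer norms at most $\sqrt N$, $\sqrt{N+1}$ and $\sqrt2$. This is checked on monomials. The first bound follows from $N(m+2N-2)\le mN^2$.

For the second, let $a$ have degree $N$. The function $(y_i\partial_m-y_m\partial_i)\cS[a]$ is harmonic and even, with trace $y_ia$. Therefore
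\[
\cC[y_ia]=y_i\,\cC[a]-y_m\int_0^{y_m}\partial_i\cC[a].
\]
It follows that $|\cC[y_ia]|_F^2\le6(N+1)|\cC[a]|_F^2$, and we conclude because $6(N+1)/(m+2N)\le3$.

\emph{Step 2. A formal solution.} Write $p=\cS[b]$, with $b$ homogeneous of degree $k-1$, and set
\[
P=\sum_{i\geq0}\frac{(-1)^i}{(2i+1)!}\Delta'^i\big[(y_m-\zeta)^{2i+1}b\big].
\]
Expand $(y_m-\zeta)^{2i+1}=\sum_j\frac{(-\zeta)^j}{j!}\partial_m^jy_m^{2i+1}$, and let $(\zeta^j)_l$ be the part of $\zeta^j$ of degree $l\geq2j$. The term with indices $(i,j,l)$ has degree $k+l-j\geq k+l/2$, and it vanishes unless $2i\le k-1+l$. Each degree thus receives finitely many terms, and $P$ is a well defined formal power series. It vanishes upon substituting $y_m=\zeta(y')$, since the $i$-th summand contains only $2i$ derivatives. Summing first in $i$ gives
\begin{equation}\label{e:P}
P=p+\sum_{j\geq1}\sum_{l\geq2j}\frac{(-1)^j}{j!}\partial_m^{j-1}\cC[(\zeta^j)_l\,b].
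\end{equation}
So the homogeneous parts $P_N$ of $P$ are harmonic, and the lowest one is $p$.

\emph{Step 3. Convergence.} Let $\Theta(t)=\sqrt m\sum_\beta|c_\beta|(2t)^{|\beta|}$. This function is holomorphic near $0$, with $|\Theta(t)|\le C|t|^2$. Since $\cC[b]=\partial_mp$, \eqref{e:ops} and \eqref{e:P} give, for small $t>0$,
\[
\sum_N\langle P_N\rangle t^N\le\langle p\rangle\Big(t^k+\sum_{j\geq1}\frac1{j!}\frac{d^{j-1}}{dt^{j-1}}\big(kt^{k-1}\Theta(t)^j\big)\Big).
\]
If $t\le\rho_0$, then $|\Theta(z)|\le4Ct^2<t$ on the complex disk $|z-t|\le t$. By Lagrange's inversion theorem the bracket equals $\tau^k$, where $\tau$ is the root of $\tau=t+\Theta(\tau)$ in that disk. Hence it is at most $t^k(1+4Ct)^k$. Now $\|P_N\|_\rho=c_m(2N+m)^{-1/2}\rho^N\langle P_N\rangle$ and $N\geq k$. So the series converges in $L^2(B_{\rho_0})$ to a harmonic function with the required bound. Its restriction to $\gamma$ is analytic with zero Taylor series, and therefore vanishes. \qed

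\subsection{Approximate reflection: Proof of Lemma \ref{l:reflect}}
Normalize $\|w\|_{Lr}=1$. The function $w$ extends holomorphically to the polydisk of radius $R=c(m)Lr$, with $|Dw|\le C/R$ there. On the corresponding polydisk of $\mathbb C^{m-1}$ we have $|\zeta|\le CR^2$ and $w(y',\zeta(y'))=0$. Hence $a(y')=w(y',0)$ satisfies $|a|\le CR$. By Cauchy's estimates, $|\Delta'^ia|\le CR\,(2i)!\,(4m/R^2)^i$ on the polydisk of radius $R/2$. The even part $\cC[a]$ of $w$ is thus bounded by $CR$ for $|y|\le R/(4\sqrt m)$. We fix $L$ so that this radius is at least $12r$, and conclude using $|\sigma(y)-(y',-y_m)|\le Cr^2$. \qed

\section{A Phragm\'en--Lindel\"of theorem}\label{s:PL}

The next result is classical for harmonic functions. It requires no boundary condition.

\begin{theorem}\label{t:PL}
Let $u$ be a $Q$-valued Dir-minimizer in a ball $B$ with $0\in\partial B$. If $\int_{B\cap B_r}|u|^2\le Ce^{-c/r}$ for some $c>0$ and all small $r$, then $u\equiv Q\a0$.
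\end{theorem}

We prove it with a Carleman estimate. Halavati and Spolaor \cite{HaS} showed that such estimates, with radial weights, follow from \eqref{e:var} alone. Here we need a weight which is not radial.

\begin{proof}
\emph{Step 1. Inversion.} Let $\iota(y)=y/|y|^2$. After a rotation, $\iota(B)$ is a half-space $\{y_m>L_0\}$ with $L_0>0$. Set $\kappa=|y|^{2-m}$ and $v=\kappa\,u\circ\iota$. Since $\kappa$ is harmonic,
\[
|Dv|^2=|y|^{-2m}|Du|^2\circ\iota+\dv\big(|u\circ\iota|^2\kappa\nabla\kappa\big).
\]
The same identity holds for competitors, and $|y|^{-2m}$ is the Jacobian of $\iota$. Thus $v$ is locally Dir-minimizing. Moreover $\int_{\{|y|>R\}}|y|^{-4}|v|^2\le Ce^{-cR}$.

Let $M$ be a large dimensional constant, fixed in Step 2. After dilating $v$ and applying the Caccioppoli inequality on unit balls, we may assume that for all large $L$
\begin{equation}\label{e:weighted}
\int_{\{y_m>L\}}e^{2(M+2)|y|}(|v|^2+|Dv|^2)<\infty.
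\end{equation}

\emph{Step 2. The weight.} On $\{y_m\geq L,\ |y|\le R\}$ put $\hat y=y/|y|$ and
\[
\psi=|y|+y_m\Big(M+\delta\log\frac R{|y|}\Big),\qquad\xi=\nabla\psi,\qquad\lambda=\frac{\frac12-\hat y_m^2}{|y|},\qquad b=\Delta\psi+2\lambda,
\]
where $0<\delta<1$. Then $\xi=(M+\delta\log(R/|y|))e_m+(1-\delta\hat y_m)\hat y$. Hence $|\xi|\geq M-1$, and $\hat\xi=\xi/|\xi|$ satisfies $|\hat\xi-e_m|\le2/M$. The functions $D^2\psi$, $\lambda$ and $b$ are homogeneous of degree $-1$ and independent of $R$ and $M$. Also $|y|D^2\psi=\mathrm{Id}-\hat y\otimes\hat y+O(\delta)$. We can therefore fix $\delta$ small and $M$ large so that, for all unit vectors $e\perp\xi$,
\begin{equation}\label{e:convex}
\begin{aligned}
|y|\big(D^2\psi(\hat\xi,\hat\xi)-\lambda\big)&=\tfrac12+O(\delta+M^{-1})\geq\tfrac14,\\
|y|\big(D^2\psi(e,e)+\lambda\big)&=\tfrac32-(\hat y\cdot e)^2-(\hat y\cdot\hat\xi)^2+O(\delta+M^{-1})\geq\tfrac14.
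\end{aligned}
\end{equation}

\emph{Step 3. The Carleman estimate.} Let $0\le\chi\le1$ be a cutoff supported in $\{y_m\geq L,\ |y|\le R\}$, equal to $1$ on $\{y_m\geq L+1,\ |y|\le R-1\}$, with $|\nabla\chi|\le C$. We write $F\approx0$ if
\[
\Big|\int\chi e^{2\psi}F\Big|\le C\mathcal E,\qquad\text{where}\quad\mathcal E=\int|\nabla\chi|e^{2\psi}\big(|\xi|^3|v|^2+|\xi||Dv|^2\big)
\]
and $C$ is independent of $R$. Let $a=2|\xi|^2+b$ and $A=D^2\psi+\lambda\,\mathrm{Id}$. Test \eqref{e:var} with the function $\chi e^{2\psi}a$ and the field $\chi e^{2\psi}\xi$, and subtract. We obtain
\[
4|D_\xi v|^2+2A(Dv,Dv)+2a\,v\cdot D_\xi v+v\cdot D_{\nabla a}v\approx0.
\]
In terms of $V_i=Dv_i+v_i\otimes\xi$, the left side equals
\[
4|V\xi|^2+2A(V,V)+v\cdot VY-\big(2D^2\psi(\xi,\xi)+2(\Delta\psi+\lambda)|\xi|^2+\xi\cdot\nabla b\big)|v|^2,
\]
where $Y=-4|\xi|^2\xi+2(\Delta\psi)\xi+\nabla b$. Integrating $\dv(\chi e^{2\psi}|v|^2Y)$ shows that $v\cdot VY+\frac12|v|^2\dv Y\approx0$. Therefore
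\[
4|V\xi|^2+2A(V,V)+\Big(2D^2\psi(\xi,\xi)-2\lambda|\xi|^2-(\Delta\psi)^2-\xi\cdot\nabla(\Delta\psi+b)-\tfrac12\Delta b\Big)|v|^2\approx0.
\]
By the second line of \eqref{e:convex} and Young's inequality, $A(V,V)\geq-C|y|^{-1}|V\hat\xi|^2$. By the first line, the coefficient of $|v|^2$ is at least $|\xi|^2/(2|y|)-C|\xi|/|y|^2$. We fix $L$ large, independently of $R$, and conclude that
\begin{equation}\label{e:carleman}
\int\chi e^{2\psi}\frac{|v|^2}{|y|}\le C\mathcal E.
\end{equation}

\emph{Step 4. Conclusion.} Where $R-1\le|y|\le R$ we have $\psi\le(M+2)|y|$. Where $L\le y_m\le L+1$ we have $\psi\le|y|+(L+1)(M+\delta\log R)$. Everywhere $|\xi|\le C\log R$. By \eqref{e:weighted},
\[
\mathcal E\le C(\log R)^3R^{2\delta(L+1)}.
\]
On a fixed compact set $K\subset\{y_m\geq L+2\}$, however, $e^{2\psi}\geq c_KR^{2\delta(L+2)}$. Letting $R\to\infty$ in \eqref{e:carleman} shows that $v$ vanishes on $K$. The theorem follows from (F1).
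\end{proof}

\section{Order of contact and tangent functions}\label{s:tan}

Fix $x\in Z$, and use the coordinates of Section \ref{s:harm}, so that $x=0$. Proposition \ref{p:freq} applies to $f\ominus h$ for every $h\in\mathscr H_0$, and $\ord(f\ominus h)>0$ by (F2).

\begin{prop}[Finite order of contact]\label{p:finite}
We have $\sup_{h\in\mathscr H_0}\ord(f\ominus h)<\infty$.
\end{prop}

In \cite{DZ} the sum of the sheets is made even across a straight interface. We can achieve this up to a small error, which we measure by
\[
\omega[g]=s[g]-s[g]\circ\sigma.
\]
For later use note that, with $\kappa=Q-1$ on $\Omega^+$ and $\kappa=Q$ on $\Omega^-$,
\begin{equation}\label{e:shift}
\omega[g]-\omega[g\ominus w]=(2Q-1)w-\kappa\,(w+w\circ\sigma).
\end{equation}

\begin{prop}[Balancing]\label{p:balance}
There are $h\in\mathscr H_0$ and $\eps,C>0$ such that $g=f\ominus h$ satisfies
\begin{equation}\label{e:balance}
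\|\omega[g]\|_r\le Cr^\eps\|g\|_r\quad\text{for all small }r.
\end{equation}
\end{prop}

\begin{prop}[Tangent functions]\label{p:tangent}
Let $h\in\mathscr H_0$ be such that $g=f\ominus h$ satisfies \eqref{e:balance}, and let $r_k\downarrow0$. A subsequence of $g_k=g(r_k\,\cdot)/\|g\|_{r_k}$ converges locally uniformly to a local Dir-minimizer $g_\infty$ with interface $(\{y_m=0\},0)$. Moreover:
\begin{enumerate}[(a)]
\item $\|g_\infty\|_1=1$, and $g_\infty$ is homogeneous of degree $\alpha=\ord g$;
\item $\mathring g_\infty^+$ does not vanish identically;
\item $g_\infty$ is not a function of $y_m$ alone.
\end{enumerate}
\end{prop}

\subsection{Finite order of contact: Proof of Proposition \ref{p:finite}}
Suppose the supremum is infinite. Fix a large integer $K$, set $\rho=1/K$, and choose $h$ with $\ord(f\ominus h)\geq K+1$. The lowest order term of an element of $\mathscr H_0$ is harmonic and vanishes on $\{y_m=0\}$, so it is odd. Repeated subtraction therefore gives
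\[
h=\sum_{k=1}^KP[p_k]+O(|y|^{K+1}),
\]
with $p_k$ odd, harmonic and $k$-homogeneous. For $1\le k\le K$ let $f_k=f\ominus\sum_{l<k}P[p_l]$. These are minimizers on a ball which does not depend on $K$, and $\|f_k\ominus p_k\|_r=O(r^{k+1})$ as $r\to0$. Hence $\ord f_k\geq k$ and $\|p_k\|_1\le\liminf_{r\to0}r^{-k}\|f_k\|_r$.

Since $k\rho\le1$, \eqref{e:decay} gives $\|p_k\|_\rho\le C\|f_k\|_\rho$. By Proposition \ref{p:bend},
\[
\|f_{k+1}\|_\rho\le\|f_k\|_\rho+\sqrt Q\,\|P[p_k]\|_\rho\le C_0\|f_k\|_\rho\qquad(k<K),
\]
with $C_0\geq1$ independent of $k$ and $K$. Thus $\|f_K\|_\rho\le C_0^K\|f\|_\rho\le CC_0^K$. We now apply \eqref{e:decay} to $f_K$ with $r=\theta\rho$ and $\theta=1/(eC_0)$, and find
\[
\|f_K\|_{\theta/K}\le Ce^{-K}.
\]
The barycenter minimizes the sum of squared distances, so $|\mathring f^+|\le|f_K^+|$. As $K$ is arbitrary,
\[
\int_{B_r^+}|\mathring f^+|^2\le Ce^{-2\theta/r}\quad\text{for all small }r.
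\]
Apply Theorem \ref{t:PL} in a ball contained in $\Omega^+$ and tangent to $\gamma$ at $0$. Together with (F1), it shows that $\mathring f^+$ vanishes near $0$. By Lemma \ref{l:collapse} the origin is collapsed, contradicting $0\in Z$. \qed

\subsection{Balancing: Proof of Proposition \ref{p:balance}}
If $\ord(f\ominus h_1)<\ord(f\ominus h_2)$, then the smaller number is the vanishing order of $h_1-h_2$, hence an integer. By Proposition \ref{p:finite} only finitely many orders occur. Choose $g=f\ominus h$ of maximal order $\alpha$. Let $k=\lfloor\alpha\rfloor$, fix $\eps>0$ with $\alpha+2\eps<k+1$, and set $\vartheta(r)=r^\eps\|g\|_r$. In this proof constants may depend on $g$. By \eqref{e:decay} and \eqref{e:doubling}, for small $r$ and $0<\theta\le1$,
\begin{equation}\label{e:modulus}
C^{-1}\theta^{\alpha+2\eps}\le\frac{\vartheta(\theta r)}{\vartheta(r)}\le C\theta^{\alpha+\eps}.
\end{equation}

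\emph{Step 1. The function $\omega=\omega[g]$ is almost harmonic.} The function $s=s[g]$ is in $W^{1,2}$ across $\gamma$ and is harmonic off $\gamma$. For $\chi\in C_c^\infty(B_r,\R^n)$ the function $\chi-\chi\circ\sigma$ vanishes on $\gamma$, so $\int Ds:D\chi=\int Ds:D(\chi\circ\sigma)$. Change variables by $\sigma$ on the right. Since $D\sigma$ is within $Cr$ of an orthogonal matrix on $B_{2r}$, we get
\[
\Big|\int D\omega:D\chi\Big|\le Cr\|Dg\|_{L^2(B_{2r})}\|D\chi\|_{L^2}.
\]
Let $v$ be harmonic in $B_r$ with the boundary values of $\omega$. The Poincar\'e and Caccioppoli inequalities and \eqref{e:doubling} give $\|\omega-v\|_r\le Cr\|g\|_{4r}\le C\vartheta(r)$.

\emph{Step 2. A Campanato iteration.} Let $E(r)$ be the minimum of $\|\omega-p\|_r$ over harmonic polynomials of degree at most $k$, and let $p_r$ attain it. Approximating $v-p_r$ by its Taylor polynomial, we find for $\theta\le\frac12$
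\[
E(\theta r)\le C\theta^{k+1}E(r)+C_\theta\vartheta(r).
\]
By \eqref{e:modulus} we can fix $\theta$ so that $E(\theta r)/\vartheta(\theta r)\le\frac12E(r)/\vartheta(r)+C$. Hence $E\le C\vartheta$. The coefficients of degree $j\le k$ of $p_r-p_{r/2}$ are then bounded by $Cr^{-j}\vartheta(r)$. As $\alpha+\eps>k$, \eqref{e:modulus} allows us to sum these bounds over dyadic scales. We obtain a single harmonic polynomial $p$ of degree at most $k$ with
\begin{equation}\label{e:poly}
\|\omega-p\|_r\le C\vartheta(r)=O(r^{\alpha+\eps}).
\end{equation}

\emph{Step 3. Removing $p$.} If $p=0$ we are done. Otherwise, $\|\omega\|_r=O(r^\alpha)$ forces $\alpha=k$, and $p$ is $k$-homogeneous. It is odd because $\omega\circ\sigma=-\omega$. Set $\tilde g=g\ominus\frac1{2Q-1}P[p]$. Its order is at least $k$, and hence equal to $k$ by maximality. By \eqref{e:shift} and \eqref{e:poly}, $\|\omega[\tilde g]\|_r=o(r^k)$. Steps 1 and 2 apply to $\tilde g$, and the polynomial they produce must now be zero. So $\tilde g$ satisfies \eqref{e:balance}. \qed

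\subsection{Tangent functions: Proof of Proposition \ref{p:tangent}}
By \eqref{e:doubling} and the Caccioppoli inequality, the $g_k$ are bounded in $W^{1,2}$ on each ball. Convergence and minimality follow from (F2) and (F3), and clearly $\|g_\infty\|_1=1$.

Let $\Phi$ be a homogeneous polynomial on $\R^n$ of degree $l\geq1$. The functions $\sum_i\Phi(g_{k,i})$ converge, locally uniformly and weakly in $W^{1,2}_{loc}(\R^m)$, to
\begin{equation}\label{e:U}
U_\Phi=\sum_i\Phi(g_{\infty,i}).
\end{equation}
By \eqref{e:dini}, $|D_yg_k-\alpha g_k|\to0$ in $L^2_{loc}(\R^m\setminus\{0\})$. The chain rule and Euler's identity give $y\cdot\nabla U_\Phi=l\alpha U_\Phi$. Since the functions $U_\Phi$ determine $g_\infty$, this proves (a).

By \eqref{e:balance}, $s[g_\infty]$ is even. If (b) failed, Lemma \ref{l:collapse} would give $g_\infty=(Q\a w,(Q-1)\a w)$ with $w$ harmonic and odd. Evenness then means $Qw=-(Q-1)w$. So $w=0$, contradicting (a).

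If (c) failed, we would have $g_\infty^+=\sum_i\a{a_iy_m^\alpha}$ and $g_\infty^-=\sum_j\a{b_j|y_m|^\alpha}$. Fix $i$, and consider the function equal to $a_iy_m^\alpha$ above the interface and to $b_1|y_m|^\alpha$ below it. It can be varied freely without violating the interface condition, so it is harmonic. Hence $b_1$ determines $a_i$. All the $a_i$ are then equal, contradicting (b). \qed

\subsection{Unique continuation: Proof of Theorem \ref{t:uc}}
The hypothesis, continuity and the interface condition give $f^+(x)=Q\a0$. If $x$ is not collapsed, then $x\in Z$ and we may take $g$ as in Proposition \ref{p:balance}. We have $\mathring g^+=\mathring f^+$, and $\|g\|_r\geq r^{\ord g+1}$ for small $r$. Hence $\mathring g_\infty^+$ vanishes for every tangent function. This contradicts Proposition \ref{p:tangent}(b). \qed

\section{Proof of Theorem \ref{t:main}: Rectifiability of the singular set}\label{s:rect}

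It remains to prove Theorem \ref{t:Z}. Following the strategy of Naber and Valtorta \cite{NV}, which \cite{DMSV} applied in the interior, we bound the flatness of $Z$ by the remainder in the monotonicity formula. The new issue is that the function $h$ depends on the point. For a measure $\mu$ let
\[
\beta_\mu(x,r)^2=\inf_\Pi\,r^{-m}\int_{B_r(x)}\dist(z,\Pi)^2\,d\mu(z),
\]
where $\Pi$ ranges over affine $(m-2)$-planes. We use two results, both for $m\geq3$.
\begin{enumerate}[(R1)]
\item Let $E$ be compact with $0<\HH^{m-2}(E)<\infty$, and let $\mu=\HH^{m-2}|_E$. If $\int_0^1\beta_\mu(x,r)^2\frac{dr}r<\infty$ for $\mu$-a.e.\ $x$, then $E$ is $(m-2)$-rectifiable \cite{AT}.
\item A Borel set is $(m-2)$-rectifiable if all its closed subsets of finite $\HH^{m-2}$ measure are \cite[Theorem 1.1]{DF}.
\end{enumerate}

\subsection{Decomposition into compact pieces}
For large integers $j$, let $\mathcal K_j$ be the set of pairs $(x,h)$ with the following properties. The point $x$ lies in $Z\cap\Gamma$. The function $h$ is harmonic in $B_{2/j}(x)$, vanishes on $\gamma$, and satisfies $|h|\le j$. Finally, $g=f\ominus h$ satisfies
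\[
I_{x,g}(r)\le j\quad\text{and}\quad\|\omega[g]\|_{x,r}\le jr^{1/j}\|g\|_{x,r}\qquad\text{for all }r\le1/j.
\]
These quantities are continuous under convergence of $x$ and locally uniform convergence of $h(x+\cdot)$. Thus $\mathcal K_j$ is compact, and so is its projection $Z_j\subset Z$. By Proposition \ref{p:balance} the sets $Z_j$ cover $Z\cap\Gamma$. Since $\Gamma$ is arbitrary, it suffices to show that each $Z_j$ is rectifiable.

Fix $j$ and put $\eps=1/j$. From now on constants may depend on $j$, and $r\le r_j$ with $r_j$ sufficiently small. For $z\in Z_j$ define
\[
\mathcal W(z,r)=r^{2\eps}+\min\{W_{z,f\ominus h}(r):(z,h)\in\mathcal K_j\}.
\]
By compactness $\mathcal W$ is lower semicontinuous, hence Borel. By \eqref{e:dini},
\begin{equation}\label{e:dini2}
\int_0^{r_j}\mathcal W(z,r)\frac{dr}r\le C\quad\text{for all }z\in Z_j.
\end{equation}

\subsection{The flatness estimate}

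\begin{lemma}\label{l:flat}
Let $(x,h)\in\mathcal K_j$ and $g=f\ominus h$. There is a constant $C_x$ such that, for every sufficiently small $r$, some affine $(m-2)$-plane $\Pi$ satisfies
\[
r^{-2}\dist(z,\Pi)^2\le C_x\big(W_{x,g}(r)+\mathcal W(z,r)\big)\quad\text{for all }z\in Z_j\cap B_r(x).
\]
\end{lemma}

\begin{proof}
\emph{Step 1. Comparing two centers.} Let $z\in Z_j\cap B_r(x)$, and let $(z,h')$ attain the minimum in $\mathcal W(z,r)$. Put $w=h'-h$ and $g'=f\ominus h'=g\ominus w$. Put also $a=\|g\|_{x,r}$ and $a'=\|g'\|_{z,r}$. Since $|w|\le|g|+|g'|$, \eqref{e:doubling} gives $\|w\|_{x,Lr}\le C(a+a')$, with $L$ as in Lemma \ref{l:reflect}. By \eqref{e:shift}, that lemma and the definition of $\mathcal K_j$,
\[
\|w\|_{x,6r}\le C\|\omega[g]\|_{x,6r}+C\|\omega[g']\|_{z,7r}+Cr(a+a')\le Cr^\eps(a+a').
\]
It follows that $a'\le Ca+Cr^\eps a'$, and so $a'\le Ca$. Interior estimates now give
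\begin{equation}\label{e:w}
|w|+r|Dw|\le Cr^\eps a\quad\text{on }B_{5r}(x).
\end{equation}

\emph{Step 2. A quadratic form.} For $v\in\R^m$ let
\[
q_r(v)=\min_{c\in\R}\frac1{r^ma^2}\int_{B_{4r}(x)\setminus B_{2r}(x)}|rD_vg-cg|^2.
\]
This is the squared distance from a line, in a Hilbert space, of a vector depending linearly on $v$. So $q_r$ is a nonnegative quadratic form, and $q_r(v)\le C|v|^2$ by the Caccioppoli inequality. With $I=I_{x,g}(r)$ and $I'=I_{z,g'}(r)$, we have on each sheet
\[
D_{z-x}g-(I-I')g=(D_{y-x}g-Ig)-(D_{y-z}g'-I'g')-(D_{y-z}w-I'w).
\]
The annulus in the definition of $q_r$ is contained in $B_{5r}(z)\setminus B_r(z)$. By \eqref{e:w} and $a'\le Ca$, we obtain
\begin{equation}\label{e:q}
q_r\Big(\frac{z-x}r\Big)\le C\big(W_{x,g}(r)+\mathcal W(z,r)\big).
\end{equation}

\emph{Step 3. Nondegeneracy.} We claim that the largest eigenvalue of $q_r|_{T_x\gamma}$ is at least some $c_x>0$ for all small $r$. Otherwise $q_{r_k}|_{T_x\gamma}\to0$ along some sequence $r_k\downarrow0$. Let $g_k\to g_\infty$ be as in Proposition \ref{p:tangent}, and fix $v\in T_x\gamma$. There are numbers $c_k$ with $|D_vg_k-c_kg_k|\to0$ in $L^2(B_4\setminus B_2)$. They are bounded, since the $g_k$ have bounded energy and $g_\infty$ does not vanish identically on this annulus. So we may assume $c_k\to c$.

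The functions in \eqref{e:U} then satisfy $D_vU_\Phi=lc\,U_\Phi$ on the annulus. The two sides are homogeneous of the different degrees $l\alpha-1$ and $l\alpha$. Hence both vanish, and $D_vU_\Phi=0$ on $\R^m$. As $v$ and $\Phi$ are arbitrary, this contradicts Proposition \ref{p:tangent}(c).

\emph{Step 4. Conclusion.} Let $e\in T_x\gamma$ be a unit eigenvector for that eigenvalue, so that $q_r(v)\geq c_x(v\cdot e)^2$ on $T_x\gamma$. Take $\Pi=x+(T_x\gamma\cap e^\perp)$. The component of $(z-x)/r$ normal to $T_x\gamma$ is at most $Cr$, and $r^2\le\mathcal W(z,r)$. The lemma therefore follows from \eqref{e:q}.
\end{proof}

\subsection{Proof of Theorem \ref{t:Z}}
By (R2) it suffices to consider a closed subset of $Z_j$ with finite $\HH^{m-2}$ measure. By the upper density bound for Hausdorff measures, such a set is, up to a null set, a countable union of compact sets $E$ of positive measure for which $\mu=\HH^{m-2}|_E$ satisfies $\mu(B_r(z))\le C_Er^{m-2}$ on all balls. Fix such an $E$. For $x\in E$ and small $r$, Lemma \ref{l:flat} gives
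\[
\beta_\mu(x,r)^2\le C_xC_EW_{x,g}(r)+C_x\,r^{2-m}\int_{B_r(x)}\mathcal W(z,r)\,d\mu(z).
\]
The first term is integrable against $dr/r$ by \eqref{e:dini}. So is the second for $\mu$-a.e.\ $x$, because Fubini's theorem and \eqref{e:dini2} give
\[
\int\!\!\int_0^{r_j}r^{2-m}\int_{B_r(x)}\mathcal W(z,r)\,d\mu(z)\frac{dr}r\,d\mu(x)\le C_E\int\!\!\int_0^{r_j}\mathcal W(z,r)\frac{dr}r\,d\mu(z)<\infty.
\]
By (R1), $E$ is rectifiable. This proves Theorem \ref{t:Z}, and with it Theorem \ref{t:main}. \qed

\section{A smooth interface with many genuine singularities}\label{s:ex}

We now prove Theorem \ref{t:ex}. Like the examples of \cite{Hirsch,DDHM}, ours starts from a holomorphic function which is flat on a large boundary set. We then make branch points accumulate on that set. It suffices to treat $m=2$, since by Fubini's theorem a minimizer remains one when dummy variables are added. Identify $\R^2$ with $\mathbb C$, and take $\Omega=B_2$, $\Omega^+=\DD=B_1$ and $\gamma=\partial\DD$.

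\emph{Step 1. A smooth square root.} Let $E\subset\gamma$ be the symmetric Cantor set whose $k$-th generation consists of $2^k$ arcs of length $2^{-k}(k+1)^{-2}$. It has measure zero and, by the mass distribution principle, dimension $1$. Its complementary arcs $J$ satisfy $\sum|J|\,|\log|J||<\infty$, since the $k$-th generation contributes $O(k^{-2})$. For any closed null set with this property there is a function $G\in C^\infty(\overline\DD)$, holomorphic and without zeros in $\DD$, which vanishes on $E$ with all its derivatives \cite[Theorem 3.3]{TW}.

Let $(e_k)_{k\geq1}$ be dense in $E$. Let $\mathcal B$ be the Blaschke product with simple zeros $a_k=(1-2^{-k})e_k$; these accumulate exactly on $E$. For $|z|\le1$ we have $|1-\bar a_kz|\geq\frac12\dist(z,E)$. Hence
\[
|\mathcal B'(z)|\le\sum_k\frac{1-|a_k|^2}{|1-\bar a_kz|^2}\le C\dist(z,E)^{-2},
\]
and $F=G^2\mathcal B$ is Lipschitz on $\overline\DD$. On each arc $J$ we can write $\mathcal B(e^{it})=e^{i\theta(t)}$, with $\theta'(t)=\sum_k(1-|a_k|^2)|e^{it}-a_k|^{-2}$. Every derivative of $\theta$ is bounded by a constant times a negative power of $\dist(e^{it},E)$. Therefore $u=Ge^{i\theta/2}$, extended by zero on $E$, belongs to $C^\infty(\gamma)$. It satisfies $u^2=F$.

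\emph{Step 2. The map.} Split the Fourier series of $u$ as $u=u_++u_-$, with $u_+$ holomorphic inside $\gamma$ and $u_-$ holomorphic outside. Both are smooth up to $\gamma$. Define
\[
f^+(z)=\sum_{w^2=F(z)}\a{w-u_+(z)},\qquad f^-=\a{u_-},\qquad\varphi=-u-u_+\in C^\infty(\gamma).
\]
On $\gamma$ we have $f^+=\a{u-u_+}+\a{-u-u_+}=f^-+\a\varphi$. The two-valued square root of $F$ has energy density $|F'|^2/|F|=\Delta|F|$, whose integral over $\DD$ is at most $2\pi\sup|F'|$. So $f$ is a $\frac32$-map with interface $(\gamma,\varphi)$.

\emph{Step 3. Minimality.} We use the standard calibration of holomorphic maps; see \cite{Spadaro} for the interior case. Every $v\in W^{1,2}(\Omega,\mathcal A_2(\R^2))$ satisfies
\[
\int\chi\sum_i\det Dv_i=-\int d\chi\wedge\sum_iv_i^1\,dv_i^2\qquad\text{for all }\chi\in C_c^\infty(\Omega).
\]
For Lipschitz $v$ this holds because the graph of $v$ has no boundary over $\Omega$ \cite[Theorem 2.1]{DS2}. The general case follows by the usual Lipschitz truncation with the maximal function.

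Let $g$ be a competitor for $f$. Add the same smooth extension of $\varphi$ to $f^-$ and to $g^-$ as a second sheet. Apply the identity to both maps, with $\chi=1$ near the compact set where they differ. This gives $\int\sum_i\det Dg_i=\int\sum_i\det Df_i$. Now $|A|^2\geq2\det A$, with equality for complex linear $A$. Hence $\Dir(g,\Omega)\geq\Dir(f,\Omega)$.

\emph{Step 4. The singularities.} Each $a_k$ is a simple zero of $F$, so $f^+$ has no continuous selection near $a_k$. Every neighborhood of a point of $E$ contains some $a_k$. Thus every point of $E$ is a genuine singularity. \qed

\end{document}
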